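# Global magnetic confinement for the three-dimensional axisymmetric Vlasov–Maxwell system in a tokamak

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the relativistic Vlasov–Maxwell system in a perfectly conducting solid torus of arbitrary cross-section, with several species and axisymmetric data of any size. If the flux function of a static external magnetic field blows up fast enough at the wall, the solution is global and smooth, and the plasma never touches the wall. In a bounded field of strength $\lambda\gg1$ with closed flux surfaces, the solution is smooth up to time $\lambda^{1/13}$, and every particle stays near its initial flux surface. Both results follow from the canonical momentum argument of Nguyen, Nguyen and Strauss, combined with a new momentum bound that is sublinear in the external field.

## 1. Introduction

### The problem

Let $(r,\varphi,z)$ be cylindrical coordinates. Let $D$ be a smooth bounded domain in the $(z,r)$-plane with $\overline D\subset\{r>0\}$, and let $\Omega\subset\mathbb R^3$ be its solid of revolution. Write $\nu$ for the normal to $\partial\Omega$, and put $d(x)=\operatorname{dist}(x,\partial\Omega)$. For $p\in\mathbb R^3$ put $p_0=\sqrt{1+|p|^2}$ and $v=p/p_0$.

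For finitely many species with charges $q_\alpha\neq0$, consider
$$
\begin{gathered}
\partial_tf_\alpha+v\cdot\nabla_xf_\alpha+q_\alpha\big(E+v\times(B+B^e)\big)\cdot\nabla_pf_\alpha=0,\\
\partial_tE=\operatorname{curl}B-j,\quad \partial_tB=-\operatorname{curl}E,\quad \operatorname{div}E=\rho,\quad \operatorname{div}B=0,\\
(\rho,j)=\sum_\alpha q_\alpha\int(1,v)f_\alpha\,dp,\qquad E\times\nu=0,\ \ B\cdot\nu=0\ \text{ on }\partial\Omega .
\end{gathered}\tag{1.1}
$$
Unequal rest masses reduce to this form by rescaling $p$ and $f_\alpha$. The prescribed external field is
$$
B^e=\nabla\psi\times\nabla\varphi+I\,\nabla\varphi,\qquad \psi,I\in C^\infty(D).\tag{1.2}
$$
The level sets of $\psi$ are its flux surfaces. We write $U=(E,B)$.

Initial data are **admissible** if they satisfy the following conditions.

- $0\le f_\alpha^0\in C_c^\infty(\Omega\times\mathbb R^3)$ and $U^0\in C^\infty(\overline\Omega)$.
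- $f^0_\alpha(Ox,Op)=f^0_\alpha(x,p)$, $E^0(Ox)=OE^0(x)$ and $B^0(Ox)=OB^0(x)$ for all rotations $O$ about the $z$-axis.
- Both divergence constraints hold. On $\partial\Omega$, $B^0\cdot\nu=0$ and $\nu\times\operatorname{curl}^{2k}E^0=\nu\times\operatorname{curl}^{2k+1}B^0=0$ for all $k\ge0$.

The last conditions are the usual compatibility conditions. Any $f^0_\alpha$ as above, with its Dirichlet electrostatic field and $B^0=0$, is admissible.

A **confined solution** on $[0,T_*)$ is a solution with $f_\alpha\in C_c^\infty([0,T]\times\Omega\times\mathbb R^3)$ and $U\in C^\infty([0,T]\times\overline\Omega)$ for every $T<T_*$. It needs no boundary condition for $f_\alpha$. A **particle** is a characteristic $(x(t),p(t))$ of species $\alpha$ that starts in $\operatorname{supp}f^0_\alpha$.

### Previous results

Nguyen, Nguyen and Strauss [18] proved global confinement for the 1.5D system on an interval. Jang, Strain and Wong [15] proved it for rotationally symmetric solutions in a planar annulus. They present their result as a first step toward the three-dimensional toroidal problem. In both papers the unknowns depend on one space variable. For the Vlasov–Poisson system, confinement in a torus is due to Caprino, Cavallaro and Marchioro [5].

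Without a wall or an external field, large-data global regularity is known in 2.5 dimensions [10, 17] and in $\mathbb R^3$ with cylindrical symmetry [22]. A recent preprint [19] proves it for one species in $\mathbb R^3$ without symmetry.

With a conducting wall in three dimensions, there are global weak solutions [13], local Lipschitz solutions in a half-space [4], and global solutions near steady states in a half-space [14]. For strong external fields, a lifespan independent of the field strength is known for dilute plasmas in $\mathbb R^3$ [6].

### New results

**Theorem 1 (global confinement).** *Suppose that for some $\gamma>4$ and $C_0>0$,*
$$
d^{-\gamma}\le C_0(1+|\psi|),\qquad |B^e|\le C_0(1+|\psi|)^{5/4}\qquad\text{in }\Omega. \tag{1.3}
$$
*Then every admissible datum has a unique confined solution on $[0,\infty)$. There are constants $C$ and $m=m(\gamma)$ such that*
$$
|p|+d(x)^{-1}\le C(1+t)^m\qquad\text{on }\operatorname{supp}f_\alpha(t).
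$$

For example, $I$ may be any bounded smooth function, and near the wall $\psi$ may equal $d^{-\gamma}$ with $\gamma>4$, or $e^{1/d}$.

**Theorem 2 (finite fields).** *Let $(\psi,I)=\lambda(\psi_*,I_*)$ with $\psi_*,I_*\in C^\infty(\overline D)$. Fix an admissible datum with spatial particle support $\Sigma$, and suppose $\psi_*(\Sigma)\cap\psi_*(\partial\Omega)=\emptyset$. For all large $\lambda$, the confined solution exists on $[0,\lambda^{1/13}]$. On this interval, for each $\varepsilon>0$, every particle satisfies*
$$
|\psi_*(x(t))-\psi_*(x(0))|+\lambda^{-1}|p(t)|\le C_\varepsilon(1+t)^{7/3}\lambda^{-1/3+\varepsilon}.
$$

The hypothesis holds for every datum if the wall is a level set of $\psi_*$ whose value is not taken inside $\Omega$. Theorem 2 is a self-consistent version of the single-particle principle known in plasma physics as Tamm's theorem.

To my knowledge, Theorem 1 is the first large-data global regularity theorem for Vlasov–Maxwell in a bounded three-dimensional domain. It settles the toroidal confinement problem in the axisymmetric case. Non-axisymmetric data and barriers with $\gamma\le4$ are not covered, and the exponents are not claimed to be sharp.

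### Method

The key idea of [18] is that the canonical momentum in the symmetry direction turns a momentum bound into a bound on $\psi$ along particles. In one space variable, a cone estimate supplies a momentum bound independent of $B^e$. No such bound is available here. The external field makes particles radiate, and the radiation can reflect, focus and accelerate other particles.

We show that a bound sublinear in $B^e$ does hold, and that it suffices. Let $F=E+v\times B$ be the self-consistent force. For a confined solution on $[0,T]$, put
$$
\Theta=1+T,\qquad K=K(T)=\Theta^{1/2}\Big(1+\sup_{\rm particles}\|F(t,x(t),p(t))\|_{L^2(0,T)}\Big).
$$
This number is finite, and $K\ge1$.

**Theorem 3 (main estimate).** *Let $B^e$ be any field of the form (1.2). Suppose that $d\ge1/\Lambda$ and $|B^e|\le\beta$ along all particles on $[0,T]$, where $\Lambda,\beta\ge1$. Then for every $\varepsilon>0$,*
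$$
K\le C_\varepsilon\big(\Theta^{7/3}(\Lambda\beta)^{2/3}+\Theta^{21/2}\Lambda^4\big)^{1+\varepsilon}.
$$
*The constant depends only on $\varepsilon$, $\Omega$, the charges and the initial datum.*

The proof has three steps.

1. Velocity averaging gains $2/3$ of a derivative for the transverse current near the light cone (Section 5).
2. This regularity survives reflection at the wall (Section 6).
3. In two space variables, half a derivative of a free Maxwell field controls the Lorentz force in $L^2_t$ along every timelike curve (Section 7).

Since $1/2<2/3$, interpolation with the conserved energy closes the estimate.

The averaging method comes from [12, 7], and its combination with the wave symbol from [3]. Integrating the field along characteristics goes back to [16, 20]. We also use the transfer principle for the spaces of Bourgain and Klainerman–Machedon; see [21, §2.6].

## 2. Local theory

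The operator $\mathcal M(E,B)=(\operatorname{curl}B,-\operatorname{curl}E)$, with domain $H_0(\operatorname{curl})\times H(\operatorname{curl})$, is skew-adjoint on $L^2(\Omega)^6$ [8, Ch. VII]. It commutes with rotations about the axis.

**Proposition 4.** *Every admissible datum has a unique maximal confined solution on an interval $[0,T_*)$, and this solution is axisymmetric. If $T_*<\infty$, the particles do not remain in a compact subset of $\Omega\times\mathbb R^3$.*

*Proof.* This is the classical theory, localized by finite speed of propagation.

Let $j$ be smooth and compactly supported in $\Omega$. The compatibility conditions put the solution of $\partial_tU=\mathcal MU-(j,0)$ in the domain of every power of $\mathcal M$. The evolution preserves $\operatorname{div}B=0$ and $B\cdot\nu=0$, and $\partial_t\operatorname{div}E=-\operatorname{div}j$. Regularity for the div–curl system [1, §2] therefore gives
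$$
\|U(t)\|_{H^k}\le C_k\Big(\|U^0\|_{H^k}+\int_0^t\|j\|_{H^k}\Big).\tag{2.1}
$$

Suppose the particles remain in a fixed compact set. Choose $\chi_0\in C_c^\infty(\Omega)$ equal to $1$ near its spatial projection. In the Vlasov equation we may replace the total field by $\mathcal U=\chi_0(E,B+B^e)$. The usual commutator estimate for $f=(f_\alpha)$ is
$$
\tfrac{d}{dt}\|f\|_{H^k}\le C(1+\|\mathcal U\|_{W^{1,\infty}})\|f\|_{H^k}+C\|\nabla_{x,p} f\|_\infty(1+\|U\|_{H^k}).\tag{2.2}
$$

Speeds are less than $1$, so for a short time all Picard iterates stay a fixed distance from the wall. By (2.1) and (2.2), they are bounded in $H^5$ on a short interval, and then in every $H^k$ on that interval. The $L^2$ estimate for differences gives convergence and uniqueness. Uniqueness gives axisymmetry. By the same estimates, the solution continues as long as the particles remain in a compact set and $\mathcal U$ and $f$ remain bounded in $W^{1,\infty}$.

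Now suppose $T_*<\infty$ and the particles remain in a compact set. Choose $t_0<T_*$ with $T_*-t_0<\operatorname{dist}(\operatorname{supp}\chi_0,\partial\Omega)$. A backward light cone with vertex in $[t_0,T_*)\times\operatorname{supp}\chi_0$ and base at time $t_0$ misses the wall. Thus the Glassey–Strauss estimates for bounded momenta [11], [9, Ch. 5], [2] apply in these cones. The first is
$$
|U(t,x)|\le C+C\int_{t_0}^t\|\mathcal U\|_\infty .
$$
The second, valid once $\mathcal U$ is bounded, is
$$
|\nabla_xU(t,x)|\le C\log\Big(2+\sup_{s\le t}\|\nabla_{x,p}f(s)\|_\infty\Big)+C\int_{t_0}^t\|\nabla_{t,x}\mathcal U\|_\infty .
$$
The references state these with $\mathcal U=U$. In their derivation the force enters only when $(\partial_t+v\cdot\nabla_x)f_\alpha$ is replaced using the Vlasov equation, so they hold as written here.

The first estimate and Gronwall's lemma bound $U$ on $\operatorname{supp}\chi_0$. Put $\Phi(t)=1+\sup_{\operatorname{supp}\chi_0}|\nabla_xU(t)|$. Maxwell's equations give $\|\nabla_{t,x}\mathcal U\|_\infty\le C\Phi$. The characteristic equations bound the logarithm above by $C+C\int_{t_0}^t\Phi$. Hence $\Phi\le C+C\int_{t_0}^t\Phi$. So $\Phi$ and $\nabla_{x,p}f$ are bounded, and the solution continues past $T_*$. This is a contradiction. ∎

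## 3. Theorem 3 implies Theorems 1 and 2

From (1.2) we have $re_\varphi\cdot(v\times B^e)=-v\cdot\nabla\psi$. Along a particle, therefore,
$$
\frac{d}{dt}\big(rp_\varphi+q_\alpha\psi\big)=q_\alpha rF_\varphi,\qquad \frac{dp_0}{dt}=q_\alpha v\cdot F .
$$
The first identity is the toroidal form of the one in [18]. Since $\int_0^T|F|\,dt\le K$, we obtain
$$
p_0(t)+|\psi(x(t))-\psi(x(0))|\le CK(T),\qquad 0\le t\le T,\tag{3.1}
$$
with $C$ independent of $B^e$.

*Proof of Theorem 1.* Let $T<T_*$. By (3.1) and (1.3), Theorem 3 applies with $\Lambda=CK^{1/\gamma}$ and $\beta=CK^{5/4}$. It gives
$$
K\le C_\varepsilon(\Theta^{21/2}K^{\vartheta})^{1+\varepsilon},\qquad \vartheta=\max\Big\{\frac4\gamma,\ \frac56+\frac2{3\gamma}\Big\}<1 .
$$
Choose $\varepsilon$ with $\vartheta(1+\varepsilon)<1$. Then $K\le C\Theta^m$. By (3.1) and (1.3), this gives the stated bound on $|p|+1/d$. Proposition 4 then gives $T_*=\infty$. ∎

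*Proof of Theorem 2.* Let $2\eta_0>0$ be the distance between $\psi_*(\Sigma)$ and $\psi_*(\partial\Omega)$. Let $\Delta(T)$ be the maximum of $|\psi_*(x(t))-\psi_*(x(0))|$ over all particles and all $t\le T$. This function is continuous on $[0,T_*)$, and $\Delta(0)=0$.

Suppose $\Delta(T)\le\eta_0$ and $T\le\lambda^{1/13}$. Then the particles lie in a compact subset of $\Omega$ that does not depend on $\lambda$. So Theorem 3 applies with $\Lambda=C$ and $\beta=C\lambda$. Since $\Theta^{21/2}\le C\Theta^{7/3}\lambda^{2/3}$, it gives, after renaming $\varepsilon$,
$$
K\le C_\varepsilon\Theta^{7/3}\lambda^{2/3+\varepsilon}.
$$
By (3.1) this yields the stated estimate. In particular $\Delta(T)\le C\lambda^{-1/13}\le\eta_0/2$ for large $\lambda$.

By continuity, the estimate holds for all $T<T_*$ with $T\le\lambda^{1/13}$. Proposition 4 then gives $T_*>\lambda^{1/13}$. ∎

## 4. Notation and particle estimates

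The rest of the paper proves Theorem 3. Constants in $\lesssim$ depend only on $\Omega$, the charges and the datum. Put
$$
Z=K^{1/2}\beta+\Lambda K^{3/2}+K^{5/3}.
$$

### Reduction to the plane

Use the coordinates $y=(z,r)$, and take components in the right-handed frame $(e_z,e_r,e_\varphi)$. Axisymmetric fields become functions on $D$. Since $r$ is bounded above and below, the norms of $L^2(\Omega)$ and $L^2(D)$ are equivalent.

Let $\nabla_0=(\partial_{y_1},\partial_{y_2},0)$, and let $\operatorname{div}_0$ and $\mathcal M_0$ be the divergence and Maxwell operators formed with $\nabla_0$. Then
$$
\mathcal M=\mathcal M_0+r^{-1}\mathcal M_1,\qquad \operatorname{div}E=r^{-1}\operatorname{div}_0(rE),
$$
where $\mathcal M_1$ is a constant matrix.

For each species, $g=rf_\alpha$, extended by zero to all $y\in\mathbb R^2$, satisfies
$$
\partial_tg+v\cdot\nabla_0g+\nabla_p\cdot(Gg)=0,\qquad G=q_\alpha(F+v\times B^e)+\frac{(0,\,p_3^2,\,-p_2p_3)}{rp_0}.\tag{4.1}
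$$
On the support of $g$ we have $|G|\lesssim|F|+\beta+p_0$.

### Fourier notation

A hat denotes the Fourier transform in $(t,y)$, with dual variables $(\tau,\xi)$. We write $\mathcal F$ for the transform in $y$ alone. Identify $\xi$ with $(\xi,0)\in\mathbb R^3$, and put
$$
\mu=|\xi|,\qquad \omega=\xi/\mu,\qquad \sigma=\big||\tau|-\mu\big|,\qquad \langle a\rangle=\Lambda+|a|,\qquad \|u\|_s=\|\langle\mu\rangle^s\mathcal Fu\|_{L^2}.
$$
Note that the bracket and the norms depend on $\Lambda$.

Let $\mathbb Q$ be the multiplier $\omega\otimes\omega$, and let $\mathbb P=1-\mathbb Q$. These operators, like $\operatorname{div}_0$, act on $E$ and $B$ separately. The symbol of $\mathcal M_0$ vanishes on the range of $\mathbb Q$. On the range of $\mathbb P$ it has eigenvalues $\pm i\mu$, with orthogonal eigenprojections $\Pi_\pm(\xi)$. Hence
$$
\|\mathbb Pu\|_1\lesssim\Lambda\|u\|_{L^2}+\|\mathcal M_0u\|_{L^2},\qquad
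\|\mathbb Qu\|_{2/3}\lesssim\Lambda^{2/3}\|u\|_{L^2}+\Lambda^{-1/3}\|\operatorname{div}_0u\|_{L^2}.\tag{4.2}
$$

### Conservation laws

The characteristic flow preserves $dx\,dp$. The energy $\sum_\alpha\iint p_0f_\alpha+\frac12\int|U|^2$ is conserved, because $B^e$ does no work and $E\times\nu=0$ on the wall.

For $N=1,2,4,\dots$ let $S_N=\{p:N/2\le p_0\le2N\}$. Then
$$
\|f_\alpha(t)\|_\infty+\|U(t)\|_{L^2}\lesssim1,\qquad \int_\Omega\int_{S_N}f_\alpha\,dp\,dx\lesssim N^{-1}.\tag{4.3}
$$
By (3.1), only shells with $N\lesssim K$ are occupied. All sums over $N$ are restricted to this range.

**Lemma 5.** *We have*
$$
N\int_0^T\!\!\int_\Omega\int_{S_N}|F|^2f_\alpha\,dp\,dx\,dt\lesssim K^2\min\{N,\ K^2/N^2\}.
$$

*Proof.* Let $m_N$ be the $f^0_\alpha$-mass of the particles that visit $S_N$ during $[0,T]$. In Lagrangian variables, the left side is at most $NK^2m_N$. Clearly $m_N\lesssim1$, so it remains to prove $m_N\lesssim K^2/N^3$.

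This is trivial if $N$ is at most eight times the largest initial value of $p_0$. Otherwise, each particle that visits $S_N$ has a time interval, of length $l$ say, on which $p_0\ge N/4$ and $p_0$ increases by $N/4$. By Cauchy–Schwarz, $N\lesssim l^{1/2}K\Theta^{-1/2}$. Thus this particle satisfies
$$
\int_0^Tp_0\,dt\ge Nl/4\gtrsim\Theta N^3/K^2 .
$$
Integrate against $f^0_\alpha$. Conservation of energy gives $m_N\Theta N^3/K^2\lesssim\Theta$. ∎

## 5. Velocity averaging near the light cone

**Proposition 6.** *There are compactly supported functions $R,J,R'$ on $\mathbb R\times\mathbb R^2$, continuous together with all their $y$-derivatives, such that $(R,J)=(r\rho,rj)$ for $0\le t\le T$ and*
$$
\partial_tR+\operatorname{div}_0J=R',\qquad \sup_t\|(R,J,R')(t)\|_{L^2}\lesssim K.\tag{5.1}
$$
*Moreover, there are functions $\mathfrak a,\mathfrak b\ge0$ of $(\tau,\xi)$ such that*
$$
|\widehat R|\lesssim\mu^{-1/4}\mathfrak a,\qquad
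|\widehat{\mathbb PJ}|\lesssim \mathbf 1_{\sigma\le\mu}\,\langle\mu\rangle^{-7/8}\sigma^{5/8}\,\mathfrak a+\langle\mu\rangle^{-2/3}\mathfrak b,\tag{5.2}
$$
$$
\mathfrak a\le\Lambda^{-5/12}\mathfrak b,\qquad \|\mathfrak a\|_{L^2}\lesssim\Theta^{1/2}Z^{5/8},\qquad \|\mathfrak b\|_{L^2}\lesssim\Theta^{1/2}Z^{2/3}.\tag{5.3}
$$

*Proof.* It suffices to treat the contribution of one species and then sum.

**Step 1: extension in time.** Extend $g$ to $t<0$ and $t>T$ by the free transport $\partial_t+v\cdot\nabla_0$, and call the result $\bar g$. Choose a smooth $\eta(t)$ that equals $1$ on $[0,T]$, is supported in $[-1,T+1]$, and satisfies $|\eta|+|\eta'|\lesssim1$. Put
$$
g_0=\eta\bar g,\qquad g_1=\eta'\bar g,\qquad h=\mathbf 1_{[0,T]}\,Gg .
$$
With $\ell(p)=\tau+v\cdot\xi$, equation (4.1) becomes
$$
i\ell\,\widehat g_0=\widehat g_1-\nabla_p\cdot\widehat h.\tag{5.4}
$$
Define $(R,J,R')=q_\alpha\int(g_0,vg_0,g_1)\,dp$. By (4.3), $\|\bar g(t)\|_{L^2(\mathbb R^2\times S_N)}\lesssim N^{-1/2}$ for all $t$. Since $|S_N|\lesssim N^3$, Cauchy–Schwarz bounds the norm in (5.1) by $C\sum_NN\lesssim K$. This proves (5.1).

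**Step 2: the functions $\mathfrak a$ and $\mathfrak b$.** Define the following functions of $(\tau,\xi)$:
$$
A_N=N^{3/2}\big(\|\widehat g_0\|_{L^2(S_N)}+\|\widehat g_1\|_{L^2(S_N)}\big),\qquad
\Gamma_N=N^{1/2}\|\widehat h\|_{L^2(S_N)}+\Lambda A_N,
$$
$$
\mathfrak a=\sum_NA_N^{3/4}\Gamma_N^{1/4},\qquad \mathfrak b=\sum_NA_N^{1/3}\Gamma_N^{2/3}.
$$
The first inequality in (5.3) follows from $A_N\le\Gamma_N/\Lambda$. Plancherel's theorem, (4.3) and Lemma 5 give
$$
\|A_N\|_{L^2}\lesssim\Theta^{1/2}N,\qquad
\|\Gamma_N\|_{L^2}\lesssim\Theta^{1/2}\big(\beta+\Lambda N+K\min\{N^{1/2},K/N\}\big).
$$
Apply Hölder's inequality and sum over $N\lesssim K$. Using $\sum_N\min\{N^{2/3},K^{2/3}N^{-1/3}\}\lesssim K^{4/9}$, we get
$$
\begin{aligned}
\|\mathfrak b\|_{L^2}&\lesssim\Theta^{1/2}\big(K^{1/3}\beta^{2/3}+\Lambda^{2/3}K+K^{10/9}\big)\lesssim\Theta^{1/2}Z^{2/3},\\
\|\mathfrak a\|_{L^2}&\lesssim\Theta^{1/2}\big(K^{3/4}\beta^{1/4}+\Lambda^{1/4}K\big)\lesssim\Theta^{1/2}Z^{1/4}K^{5/8}\le\Theta^{1/2}Z^{5/8}.
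\end{aligned}
$$
This proves (5.3).

**Step 3: one shell at one frequency.** Take a smooth partition of unity $\phi_N(p)$ with $\operatorname{supp}\phi_N\subset S_N$ and $|\nabla\phi_N|\lesssim1/N$. Fix $N$ and $(\tau,\xi)$ with $\xi\ne0$, and write $A=A_N$, $\Gamma=\Gamma_N$. We must estimate
$$
\mathcal I_k=\int\phi_N\,k\,\widehat g_0\,dp\qquad\text{for } k=1\ \text{ and }\ k=v_\perp:=v-(v\cdot\omega)\omega .
$$
Cauchy–Schwarz gives the trivial bound $|\mathcal I_k|\lesssim A$. In particular we may assume $A>0$.

We use three facts. First, for smooth $m$ supported in $S_N$, (5.4) and integration by parts give
$$
\Big|\int m\,\ell\,\widehat g_0\,dp\Big|\lesssim N^{-3/2}\big\||m|+N|\nabla_pm|\big\|_{L^2}\,\Gamma.\tag{5.5}
$$

Second, on the sphere $|p|=s$, the set $\{|\ell|\le\delta\}$ lies in a slab of width $2\delta p_0/\mu$. Its area is therefore at most $4\pi s\delta p_0/\mu$. Integrating in $s$, and then summing over dyadic values of $|\ell|$, gives
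$$
|S_N\cap\{|\ell|\le\delta\}|\lesssim\frac{N^3\delta}{\mu},\qquad
\int_{S_N\cap\{|\ell|\ge\delta\}}|\ell|^{-n}\,dp\lesssim\frac{N^3\delta^{1-n}}{\mu}\quad(n=2,4).\tag{5.6}
$$

Third, $\nabla_p\ell=\mu\,(\omega-(v\cdot\omega)v)/p_0$. Both $|v_\perp|^2$ and $|\omega-(v\cdot\omega)v|^2$ are at most
$$
1-(v\cdot\omega)^2\le2(1-|v\cdot\omega|)\le2(\sigma+|\ell|)/\mu .
$$
Put $\kappa=\sigma$ if $k=v_\perp$, and $\kappa=\mu$ if $k=1$. In both cases, on $S_N$,
$$
|k|+N|\nabla_pk|\lesssim1,\qquad \mu|k|^2+N|k|\,|\nabla_p\ell|\lesssim\kappa+|\ell|.\tag{5.7}
$$

Let $\zeta\in C_c^\infty(-2,2)$ equal $1$ on $[-1,1]$, and let $\delta>0$. Split $\mathcal I_k$ using $\zeta(\ell/\delta)$ and $1-\zeta(\ell/\delta)$. Estimate the first part by Cauchy–Schwarz. For the second, use (5.5) with $m=\phi_Nk\,(1-\zeta(\ell/\delta))/\ell$. By (5.7), this symbol satisfies
$$
|m|+N|\nabla_pm|\lesssim(\kappa+|\ell|)\,\ell^{-2}\,\mathbf 1_{|\ell|\ge\delta}.
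$$
By (5.6) and (5.7), the two parts together give
$$
|\mathcal I_k|\lesssim\mu^{-1}(\kappa+\delta)^{1/2}\delta^{1/2}A+\mu^{-1/2}(\kappa+\delta)\delta^{-3/2}\,\Gamma .
$$

Choose $\delta$ so that the two terms are equal, that is, $\delta^2(\kappa+\delta)^{-1/2}=\mu^{1/2}\Gamma/A$. If $\delta\le\kappa$, then $\delta$ is comparable to $(\mu\kappa)^{1/4}(\Gamma/A)^{1/2}$. Otherwise it is comparable to $\mu^{1/3}(\Gamma/A)^{2/3}$. Therefore
$$
|\mathcal I_k|\lesssim\mu^{-7/8}\kappa^{5/8}A^{3/4}\Gamma^{1/4}+\mu^{-2/3}A^{1/3}\Gamma^{2/3}.\tag{5.8}
$$

**Step 4: proof of (5.2).** For $k=1$ we have $|\mathcal I_1|\lesssim\mu^{-1/4}A^{3/4}\Gamma^{1/4}$. This follows from (5.8) if $\Gamma\le\mu A$, and from the trivial bound otherwise.

For $k=v_\perp$ there are three cases.

- If $\mu\le\Lambda$, the trivial bound gives $|\mathcal I_k|\lesssim A\le\Lambda^{-2/3}A^{1/3}\Gamma^{2/3}$.
- If $\mu>\Lambda$ and $\sigma\le\mu$, use (5.8).
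- If $\sigma>\mu>\Lambda$, then $|\tau|>2\mu$, so $|\ell|\ge\mu$ for all $p$. Then (5.5) with $m=\phi_Nk/\ell$ gives $|\mathcal I_k|\lesssim\Gamma/\mu$. Together with the trivial bound, this gives $|\mathcal I_k|\lesssim\mu^{-2/3}A^{1/3}\Gamma^{2/3}$.

Summing over $N$ proves (5.2). ∎

## 6. The field in the presence of the wall

Call a scalar or matrix function $c\in C_c^\infty(D)$ a *cutoff* if $|c|\lesssim1$ and $|\nabla c|\lesssim\Lambda$. By mollifying indicator functions, choose $\chi,\widetilde\chi\in C_c^\infty(D)$ such that

- $\chi=1$ on $\{d\ge1/\Lambda\}$,
- $\widetilde\chi=1$ on $\operatorname{supp}\chi$,
- their derivatives of order $k\le2$ are $O(\Lambda^k)$.

For axisymmetric $W\in L^2(\Omega)^6$, define
$$
\|W\|_{s,\Omega}=\|(\Lambda^2-\mathcal M^2)^{s/2}W\|_{L^2(\Omega)} .
$$
The group $e^{t\mathcal M}$ preserves these norms. For $0\le s\le1$ and every cutoff $c$,
$$
\|cu\|_s+\|cu\|_{s,\Omega}\lesssim\|u\|_s,\qquad \|\mathbb P(\widetilde\chi W)\|_s\lesssim\|W\|_{s,\Omega}.\tag{6.1}
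$$
These bounds are clear for $s=0$. For $s=1$ they follow from the product rule, (4.2), and the identity $\|W\|_{1,\Omega}^2=\Lambda^2\|W\|_{L^2}^2+\|\mathcal MW\|_{L^2}^2$. Both scales of norms are defined by powers of positive self-adjoint operators. Interpolation therefore gives (6.1) for all $s\in[0,1]$, uniformly in $\Lambda$.

**Proposition 7.** $\ \sup_{0\le t\le T}\|\widetilde\chi U(t)\|_{2/3}\lesssim\Theta Z^{2/3}$.

*Proof.* We compare $U$ with a damped field on the whole plane:
$$
V(t)=-\int_{-\infty}^te^{(t-s)(\mathcal M_0-\Lambda)}(J(s),0)\,ds,\qquad (\partial_t+\Lambda-\mathcal M_0)V=-(J,0).
$$

*The transverse part of $V$.* For $\sigma\le\mu$ we have $\langle\mu\rangle^{2/3-7/8}\sigma^{5/8}\le\sigma^{5/12}$. So (5.2) and (5.3) give
$$
\langle\mu\rangle^{2/3}|\widehat{\mathbb PV}|\lesssim\frac{\langle\mu\rangle^{2/3}|\widehat{\mathbb PJ}|}{\Lambda+\sigma}\lesssim\Lambda^{-1}(1+\sigma/\Lambda)^{-7/12}\,\mathfrak b .
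$$
Apply Plancherel's theorem, and also Cauchy–Schwarz in $\tau$, using $7/12>1/2$. This gives
$$
\Lambda\Big(\int\|\mathbb PV\|_{2/3}^2\,dt\Big)^{1/2}+\Lambda^{1/2}\sup_t\|\mathbb PV\|_{2/3}\lesssim\|\mathfrak b\|_{L^2}\lesssim\Theta^{1/2}Z^{2/3}.
$$

*The longitudinal part of $V$.* Write $V=(V_E,V_B)$. By (5.1), $\|V(t)\|_{L^2}\lesssim K/\Lambda$. Also $\operatorname{div}_0V_B=0$, and
$$
(\partial_t+\Lambda)(\operatorname{div}_0V_E-R)=-\Lambda R-R' .
$$
Hence $\|\operatorname{div}_0V(t)\|_{L^2}\lesssim K$. By (4.2), $\|\mathbb QV(t)\|_{2/3}\lesssim\Lambda^{-1/3}K$.

Since $\Lambda^{2/3}K\le Z^{2/3}$, the two parts together give
$$
\sup_t\|V(t)\|_{2/3}+\Lambda\int_0^T\|V(t)\|_{2/3}\,dt\lesssim\Theta Z^{2/3}.\tag{6.2}
$$

*Comparison with $U$.* The field $W=U-\chi r^{-1}V$ lies in the domain of $\mathcal M$. On $[0,T]$ we have $\chi r^{-1}J=j$, so the current cancels:
$$
(\partial_t-\mathcal M)W=\big(\Lambda\chi r^{-1}+[\mathcal M_0,\chi r^{-1}]+\chi r^{-2}\mathcal M_1\big)V=\Lambda c_1V,
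$$
where $c_1$ is a cutoff. The initial field satisfies $\|U^0\|_{2/3,\Omega}\lesssim\Lambda^{2/3}\le Z^{2/3}$. Duhamel's formula, (6.1) and (6.2) now give
$$
\|W(t)\|_{2/3,\Omega}+\|U(t)\|_{2/3,\Omega}\lesssim\Theta Z^{2/3}.
$$
By (6.1), this bounds $\|\mathbb P(\widetilde\chi U)\|_{2/3}$.

Finally, the divergence constraints, (4.3) and (5.1) give $\|\operatorname{div}_0(\widetilde\chi U)\|_{L^2}\lesssim\Lambda+K$. By (4.2), $\|\mathbb Q(\widetilde\chi U)\|_{2/3}\lesssim\Lambda^{2/3}K\le Z^{2/3}$. ∎

## 7. The force along a particle

Fix a particle. Let $y(t)$ be its position in $D$, and let $v(t)$ be its velocity in the cylindrical frame. Then $\dot y=(v_1,v_2)$ and $|v|<1$. For a field $u=(u_E,u_B)$ on $[0,T]\times\mathbb R^2$, put
$$
\mathcal Lu(t)=u_E(t,y(t))+v(t)\times u_B(t,y(t)).
$$

**Lemma 8.** *Let $u^0=\mathbb Pu^0\in L^2(\mathbb R^2)$ have bounded Fourier support. Then*
$$
\|\mathcal L(e^{t\mathcal M_0}u^0)\|_{L^2(0,T)}\le C\|u^0\|_{\dot H^{1/2}},
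$$
*with an absolute constant $C$.*

*Proof.* In polar coordinates for $\xi$, with $n=\mp\omega$,
$$
e^{t\mathcal M_0}u^0(y)=\sum_\pm\int_{S^1}u_{\pm,\omega}(t-y\cdot n)\,d\omega,\qquad
u_{\pm,\omega}(s)=\frac1{4\pi^2}\int_0^\infty e^{\pm i\mu s}(\Pi_\pm\mathcal Fu^0)(\mu\omega)\,\mu\,d\mu .
$$
Each plane wave $u_{\pm,\omega}$ has the form $(e,n\times e)$ with $e\cdot n=0$. Its Lorentz force satisfies
$$
|e+v\times(n\times e)|^2=(1-v\cdot n)^2|e|^2+|v\cdot e|^2\le2(1-v\cdot n)|e|^2,
$$
because $|v\cdot e|^2\le(1-(v\cdot n)^2)|e|^2$.

Along the particle, the variable $s=t-y(t)\cdot n$ is increasing, and $ds=(1-v\cdot n)\,dt$. So the force of this plane wave has $L^2(0,T)$ norm at most $\sqrt2\,\|u_{\pm,\omega}\|_{L^2(\mathbb R)}$.

Now use Minkowski's inequality and Cauchy–Schwarz in $\omega$. By Plancherel's theorem,
$$
\sum_\pm\int_{S^1}\|u_{\pm,\omega}\|_{L^2}^2\,d\omega=C\int_{S^1}\int_0^\infty|\mathcal Fu^0|^2\mu^2\,d\mu\,d\omega=C'\|u^0\|^2_{\dot H^{1/2}} .
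$$
The lemma follows. ∎

### Proof of Theorem 3

Put
$$
Y=\Theta^{3/2}\Lambda Z,\qquad u=r\chi U,
$$
and fix $\theta\in(\frac12,\frac35)$. Constants may now depend on $\theta$. Along the particle $\chi=1$, so $F=r^{-1}\mathcal Lu$. We will prove
$$
\|\mathcal Lu\|_{L^2(0,T)}\lesssim\Theta^{1/2}Y^\theta.\tag{7.1}
$$

Note that $Y\ge\Lambda^2$ and $Y\geq Z$. By (4.3) and Proposition 7,
$$
\|u(t)\|_{L^2}\lesssim1,\qquad \Lambda\|\widetilde\chi U(t)\|_{2/3}\lesssim\Lambda^{1/3}Y^{2/3}.\tag{7.2}
$$
On $[0,T]\times\mathbb R^2$, the product rule gives
$$
(\partial_t+\Lambda-\mathcal M_0)u=-(J,0)+\Lambda c_2\widetilde\chi U,\qquad
\operatorname{div}_0u=(R,0)+\Lambda c_3\widetilde\chi U,\tag{7.3}
$$
where $c_2$ and $c_3$ are cutoffs.

**Step 1: the longitudinal part.** Split the Fourier integral at $\mu=Y^{1/2}$. For low frequencies use the $L^2$ bound in (7.2). For high frequencies use the divergence equation in (7.3). Cauchy–Schwarz in $\xi\in\mathbb R^2$ and (6.1) give
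$$
\|\mathbb Qu(t)\|_\infty\lesssim Y^{1/2}+Y^{-1/8}\|R(t)\|_{\dot H^{1/4}}+Y^{-1/3}\Lambda\|\widetilde\chi U(t)\|_{2/3}.
$$
By (7.2), the last term is at most $C(\Lambda Y)^{1/3}\le CY^{1/2}$. By Proposition 6, $\|R\|_{L^2_t\dot H^{1/4}}\lesssim\Theta^{1/2}Y^{5/8}$. Therefore
$$
\|\mathcal L\mathbb Qu\|_{L^2(0,T)}\lesssim\Theta^{1/2}Y^{1/2}.\tag{7.4}
$$

**Step 2: the equation for the transverse part.** Put $w(t)=e^{-t\mathcal M_0}\mathbb Pu(t)$ on $[0,T]$. Extend it by $e^{\Lambda t}w(0)$ for $t<0$, and by $e^{-\Lambda(t-T)}w(T)$ for $t>T$. Then $w$ is continuous with values in $L^2$, and
$$
\|w\|_{L^2(\mathbb R\times\mathbb R^2)}\lesssim\Theta^{1/2}.\tag{7.5}
$$

Split $\mathbb PJ=J_1+J_2$ in Fourier space, according to which term of its bound in (5.2) is larger. Then
$$
|\widehat J_1|\lesssim\langle\mu\rangle^{-5/8}\sigma^{3/8}\mathfrak a,\qquad |\widehat J_2|\lesssim\langle\mu\rangle^{-2/3}\mathfrak b .
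$$
By (7.3), $(\partial_t+\Lambda)w=G_1+G_2$, where
$$
\begin{aligned}
G_1&=-\mathbf 1_{[0,T]}\,e^{-t\mathcal M_0}(J_1,0),\\
G_2&=\mathbf 1_{[0,T]}\,e^{-t\mathcal M_0}\big(\Lambda\mathbb P(c_2\widetilde\chi U)-(J_2,0)\big)+2\Lambda\mathbf 1_{t<0}\,e^{\Lambda t}w(0).
\end{aligned}
$$
From (5.3), (6.1) and (7.2), we get
$$
\|\langle\mu\rangle^{2/3}\widehat G_2\|_{L^2}\lesssim\Theta^{1/2}\Lambda^{1/3}Y^{2/3}.\tag{7.6}
$$

We claim also that
$$
\|\langle\mu\rangle^{5/8}\langle\tau\rangle^{-3/8}\widehat G_1\|_{L^2}\lesssim\|\mathfrak a\|_{L^2}\lesssim\Theta^{1/2}Y^{5/8}.\tag{7.7}
$$
The Fourier transform of $e^{-t\mathcal M_0}(J_1,0)$ is $\sum_\pm\Pi_\pm(\widehat J_1,0)(\tau\pm\mu,\xi)$. At the shifted points, $\sigma=\big||\tau\pm\mu|-\mu\big|\le|\tau|$. This proves (7.7) without the factor $\mathbf 1_{[0,T]}$.

Multiplication by the indicator of an interval is bounded on $H^{-3/8}(\mathbb R)$, uniformly in the interval. This is the classical boundedness of the Hilbert transform for the $A_2$ weight $(1+|\tau|)^{-3/4}$. By scaling, the same constant works for the weight $(\Lambda+|\tau|)^{-3/4}$. Applying this for each $\xi$ proves (7.7).

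**Step 3: interpolation with the energy.** Let $\varpi=\langle\mu\rangle\langle\tau\rangle$. Where $\varpi\le Y$ we use (7.5). Where $\varpi>Y$ we use $|\widehat w|\lesssim\langle\tau\rangle^{-1}(|\widehat G_1|+|\widehat G_2|)$. Since $\theta<5/8$, in that region
$$
\varpi^\theta|\widehat w|\lesssim Y^{\theta-5/8}\langle\mu\rangle^{5/8}\langle\tau\rangle^{-3/8}|\widehat G_1|+Y^{\theta-2/3}\Lambda^{-1/3}\langle\mu\rangle^{2/3}|\widehat G_2| .
$$
Thus (7.5)–(7.7) give
$$
\|\varpi^\theta\widehat w\|_{L^2}\lesssim\Theta^{1/2}Y^\theta .
$$

Let $\widetilde w(\tau)$ be the Fourier transform of $w$ in time only. For $t\in[0,T]$,
$$
\mathbb Pu(t)=\frac1{2\pi}\int e^{it\tau}\,e^{t\mathcal M_0}\widetilde w(\tau)\,d\tau .
$$
Apply Lemma 8 for each $\tau$, and then Cauchy–Schwarz in $\tau$, using $\theta>1/2$:
$$
\|\mathcal L\mathbb Pu\|_{L^2(0,T)}\lesssim\int\|\widetilde w(\tau)\|_{\dot H^{1/2}}\,d\tau\lesssim\|\varpi^\theta\widehat w\|_{L^2}\lesssim\Theta^{1/2}Y^\theta .
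$$
To justify the use of Lemma 8, first truncate to $|\xi|\le\mu_0$ and then let $\mu_0\to\infty$. The truncations of $\mathbb Pu$ converge uniformly, because $u$ is smooth and compactly supported in $y$. Together with (7.4), this proves (7.1).

**Step 4: closing the estimate.** Taking the supremum of (7.1) over all particles gives $K\lesssim\Theta Y^\theta$. Since $1/\theta<2$,
$$
K^{1/\theta}\lesssim\Theta^2Y=\Theta^{7/2}\big(\Lambda\beta K^{1/2}+\Lambda^2K^{3/2}+\Lambda K^{5/3}\big).
$$
Every power of $K$ on the right is less than $1/\theta$, and $K$ is finite. Considering the largest of the three terms, we obtain
$$
K\lesssim(\Theta^{7/2}\Lambda\beta)^{\frac{1}{1/\theta-1/2}}+(\Theta^{7/2}\Lambda^2)^{\frac1{1/\theta-3/2}}+(\Theta^{7/2}\Lambda)^{\frac1{1/\theta-5/3}} .
$$
As $\theta\downarrow1/2$, the three exponents tend to $2/3$, $2$ and $3$. Choosing $\theta$ close enough to $1/2$, depending on $\varepsilon$, proves Theorem 3. By Section 3, Theorems 1 and 2 follow. ∎
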